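\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\bi}{\mathbf i}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title{The Directed Landscape in Tensor Products via One-Variable Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

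\begin{document}

\begin{abstract}
A tensor product of irreducible representations of $U(N)$ carries a last passage problem: choose a uniformly random semistandard tableau for each factor, concatenate the reading words, and take longest increasing subwords. We prove that this problem converges to the directed landscape, jointly at any finite set of times. The factors may be few or many, large or small. The hypothesis involves only their characters in one real variable. The same criterion gives the Airy point process for the random highest weight and for sums of unitarily invariant matrices, and confirms two predictions of Ahn. The main input is a Gaussian concentration inequality valid for every tensor product.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

Let $V^{(1)},\dots,V^{(n)}$ be irreducible representations of $U(N)$, and let $c_\lambda$ be the multiplicity of $V_\lambda$ in their tensor product. The formula
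\begin{equation}\label{eq:law}
\PP(\lambda)=\frac{c_\lambda\dim V_\lambda}{\dim V^{(1)}\cdots\dim V^{(n)}}
\end{equation}
defines a random highest weight. It is the quantized counterpart of the spectrum of a sum of independent unitarily invariant matrices, and its global behavior as $N\to\infty$ is well understood \cite{Bia,BG15,BG18}.

The edge was first reached by Ahn \cite{Ahn}. He obtained the Airy point process when $n$ is fixed, the highest weights have order $N$, and each limiting shape occurs sufficiently often among the factors. His method needs control of multivariable characters along a complex contour. He predicted that a condition on the real line should be enough, and proposed to study a growing number of factors.

The Airy point process is one observable of a much larger object, the \emph{directed landscape} of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, which is the conjectural scaling limit of the whole Kardar--Parisi--Zhang class. In this article we show that the directed landscape is the scaling limit of the Littlewood--Richardson rule itself. Each large factor contributes an Airy sheet, and tensoring becomes metric composition. The hypothesis is the real analyticity of a single limiting function of one variable.

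\subsection{Main Results: The Directed Landscape}

Throughout, $n$ and the highest weights $\nu^1,\dots,\nu^n$ of the factors depend on $N$. After twisting by powers of the determinant we may take the $\nu^m$ to be partitions.

Let $T_1,\dots,T_n$ be independent, with $T_m$ uniform among semistandard tableaux of shape $\nu^m$ in the letters $1,\dots,N$. The word of a tableau lists its rows from the last to the first. A \emph{block} is an interval $I\subset\{1,\dots,n\}$, and its word is the concatenation of the words of $T_m$, $m\in I$. Set
\[ L_I(i,j):=\text{length of the longest weakly increasing subword with letters in }[i,j]. \]
The Littlewood--Richardson rule in its plactic form \cite[Chapter 5]{Ful} says the following.
\begin{itemize}
\item[(LR)] The word of $I$ is Knuth equivalent to a tableau $T_I$ whose shape has the law \eqref{eq:law} for $\bigotimes_{m\in I}V^{(m)}$. Given its shape, $T_I$ is uniformly distributed.
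\end{itemize}
Since $L_I$ is a Knuth invariant, it is a function of $T_I$. In particular, $L_I(1,N)$ is the first coordinate of the random highest weight.

Define
\[ \kappa_I(u):=\sum_{m\in I}\log\frac{s_{\nu^m}(e^u,1^{N-1})}{s_{\nu^m}(1^N)},\qquad \rho(u):=\frac1{e^u-1},\qquad \sigma(u)^2:=\rho(u)(1+\rho(u)). \]
Fix a scale $h=h_N>0$ with $h\to h_\infty\in[0,\infty)$ and $h\ge e^{-CN}$. Put $r(v):=\lim h\rho(hv)$, so that $r(v)=1/v$ when $h_\infty=0$. We abbreviate
\[ \rho:=\rho(h),\qquad \sigma:=\sigma(h),\qquad \chi:=N^{1/3}/h,\qquad \Lambda:=2\chi^2/\sigma^2\asymp N^{2/3}. \]

\begin{definition}\label{def:regular}
A block $I$ is \emph{regular} if $\kappa_I''(0)=O(N/h^2)$ and, for some $v_+>1$, the limit
\[ K_I(v):=\lim_{N\to\infty}\frac1N\bigl(\kappa_I(hv)-hv\,\kappa_I'(0)\bigr) \]
exists pointwise and is real analytic on $(0,v_+)$. We then set
\[ \alpha_I(v):=-\frac{K_I''(v)}{r'(v)}\ge0,\qquad t_I:=-\tfrac12\,r'(1)\,\alpha_I'(1). \]
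\end{definition}

Both $\alpha_I$ and $t_I$ are additive in $I$. The number $\alpha_I(1)$ will be the fraction of the alphabet that a longest subword uses inside $I$, and $t_I$ will be the duration of $I$ in the landscape. We recall the directed landscape $\cL(x,s;y,t)$ in Section \ref{ssec:outline}.

\begin{theorem}\label{thm:landscape}
Let $I_1,\dots,I_d$ be consecutive regular blocks with $\alpha_{I_a}(1)>0$ and $\sum_a\alpha_{I_a}<1$ on $(0,1]$. Then $t_{I_a}>0$. Fix $0<c<1-\sum_a\alpha_{I_a}(1)$ and set
\[ j_0:=cN,\quad j_a:=j_{a-1}+\kappa''_{I_a}(h)/\sigma^2,\qquad t_0:=0,\quad t_a:=t_{a-1}+t_{I_a}. \]
For $0\le a<b\le d$ and $I=I_{a+1}\cup\dots\cup I_b$, let
\[ \cL_N^{a,b}(x,y):=\frac{L_I(i,j)-\kappa_I'(h)-\rho\cdot(j-i)}{\chi},\qquad i=\lfloor j_a+x\Lambda\rfloor,\quad j=\lfloor j_b+y\Lambda\rfloor. \]
Then $\cL_N^{a,b}(x,y)$ converges in distribution to $\cL(x,t_a;y,t_b)$, jointly in $a<b$ and uniformly for $(x,y)$ in compact sets.
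\end{theorem}

Two cases show the range of the theorem; both are verified in Section \ref{sec:applications}. A block may be a single representation with highest weight of order $N$, so one uniformly random tableau already converges to the Airy sheet. At the other extreme, take the $n$th tensor power of such a representation, with $n\to\infty$ arbitrarily slowly. Cutting it at the fractions $\theta_1<\dots<\theta_d<1$ of its length gives $t_a=\theta_a$, so every finite set of times is reached.

\begin{remark}
The convergence is locally uniform in space and finite dimensional in time. This is the multi-time convergence of \cite{DV}. We do not prove uniformity in time.
\end{remark}

Convergence to the directed landscape is known for Brownian last passage percolation \cite{DOV} and the classical integrable models with independent weights \cite{DV}, and also for the KPZ equation \cite{Wu} and colored exclusion and vertex models \cite{ACH}, among others. Here the environment inside a factor is strongly dependent, and the shape of each factor is a functional parameter. The description of tensor products by last passage operations on concatenated paths goes back to \cite{BBO}.

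\subsection{Main Results: The Airy Point Process}

The highest weight itself corresponds to the scale at which the whole alphabet is used. Write $\kappa:=\kappa_{\{1,\dots,n\}}$. Convergence to the Airy point process will mean joint convergence in distribution of the first $p$ points, for every $p$.

\begin{theorem}\label{thm:airy}
Suppose the factors can be divided into two regular blocks $I_1,I_2$ with $\alpha_{I_1}(1),\alpha_{I_2}(1)>0$, such that $\alpha_{I_1}+\alpha_{I_2}$ is less than $1$ on $(0,1)$ and equals $1$ at $1$. Then for large $N$ there is $u\sim h$ with $\kappa''(u)=N\sigma(u)^2$. For any such $u$, and $\lambda$ distributed by \eqref{eq:law},
\[ \frac{\lambda_i-\kappa'(u)-N\rho(u)}{(t_{I_1}+t_{I_2})^{1/3}\chi},\qquad i=1,2,\dots \]
converges to the Airy point process.
\end{theorem}

For a measure $\mu$, let $G_\mu(z)=\int(z-x)^{-1}d\mu(x)$, and let $g_\mu\in(0,\infty]$ be the limit of $G_\mu$ at the right end of the support. The inverse $G_\mu^{-1}$ is taken on $(0,g_\mu)$.

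\begin{corollary}\label{cor:tensor}
After a deterministic affine rescaling, $\lambda$ converges to the Airy point process in each of the following cases.
\begin{enumerate}
\item[(a)] The number $n\ge2$ is fixed. For each $m$, the empirical measure of the points $(\nu^m_i+N-i)/N$ converges to a compactly supported $\mu_m$, and their maximal distance from its support tends to $0$. The function
\[ \sum_{m=1}^nG_{\mu_m}^{-1}(u)-\frac{n-1}{1-e^{-u}} \]
has a critical point in $(0,\min_mg_{\mu_m})$.
\item[(b)] We have $n\to\infty$ and $\log n=O(N)$. All $\nu^m$ equal $\nu$, where $\nu_1=O(N)$ and $\frac1N\sum_i|\nu_i/N-f(i/N)|\to0$ for a piecewise continuous $f$ that is not almost everywhere constant.
\item[(c)] We have $n\sim\gamma N^2$ with $\gamma>0$, and all $\nu^m$ equal a fixed nonempty partition.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:matrix}
Let $X_1,\dots,X_n$ be independent unitarily invariant $N\times N$ Hermitian matrices with deterministic spectra and trace zero. Assume $\log n=o(N)$ and $\sum_m\tr X_m^2=O(N)$. Suppose the hypotheses of Theorem \ref{thm:airy} hold with
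\[ r(v)=\frac1v,\qquad K_I(v)=\lim_{N\to\infty}\frac1N\sum_{m\in I}\log\E\, e^{Nv(X_m)_{11}}. \]
Then the largest eigenvalues of $X_1+\dots+X_n$, deterministically centered and multiplied by $N^{2/3}(t_{I_1}+t_{I_2})^{-1/3}$, converge to the Airy point process.

In particular, the Airy point process appears if $n$ is fixed, the spectra converge as in Corollary \ref{cor:tensor}(a), and $\sum_mG_{\mu_m}^{-1}(u)-(n-1)/u$ has a critical point in $(0,\min_mg_{\mu_m})$.
\end{corollary}

The last statement is the Airy limit predicted in \cite[Remarks 4.2 and 5.2]{Ahn}, and Corollary \ref{cor:tensor}(a) is its quantized form. For two matrices with power law edges, Tracy--Widom fluctuations were proved by Ji and Park \cite{JP}. Case (c) for the defining representation goes back to Johansson \cite{Joh01}.

\subsection{Outline}\label{ssec:outline}

By (LR), a block can be studied in two stages: first its shape, then a uniform tableau of that shape.

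Section \ref{sec:shape} treats the shape. Gaussian concentration makes its linear statistics nearly deterministic. An outlying particle would create a singularity of $K_I$, so analyticity excludes outliers. Section \ref{sec:tableau} treats a deterministic shape without outliers and proves convergence to the Airy line ensemble and the Airy sheet. In Section \ref{sec:composition} we compose blocks and prove Theorems \ref{thm:landscape} and \ref{thm:airy}. The corollaries are derived in Section \ref{sec:applications}.

\medskip\noindent\textbf{Notation.} The letters $c,C$ denote positive constants independent of $N$. We write $\cA_1>\cA_2>\cdots$ for the parabolic Airy line ensemble \cite{PS,CH}. Its lines are continuous, $\cA_1(y)+y^2$ is stationary and ergodic, and $(\cA_i(0))_i$ is the Airy point process. We use the following facts about the Airy sheet $\cS$, a random continuous function on $\R^2$ \cite[Section 1]{DOV}.
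\begin{itemize}
\item[(S1)] $\cS(\cdot+x,\cdot+x)$ has the same law as $\cS$.
\item[(S2)] $\cS$ can be coupled with $\cA$ so that $\cS(0,\cdot)=\cA_1$ and the following holds almost surely. For rational $x>0$, $y$, $y'$ and all large $k$, the difference of the last passage values across $\cA$ from $(-\sqrt{k/2x},k)$ to $(y',1)$ and to $(y,1)$ equals $\cS(x,y')-\cS(x,y)$.
\item[(S3)] Put $\cS^t(x,y)=t^{1/3}\cS(t^{-2/3}x,t^{-2/3}y)$. Then $\cL(\cdot,s;\cdot,t)$ has the law of $\cS^{t-s}$, disjoint time intervals are independent, and $\cL(x,s;y,t)=\max_z\,[\cL(x,s;z,s')+\cL(z,s';y,t)]$ for $s<s'<t$.
\end{itemize}
Similarly, $\cA_i^t(y):=t^{1/3}\cA_i(t^{-2/3}y)$.

\section{Regularity of the Highest Weight}\label{sec:shape}

For a partition $\lambda$ with at most $N$ rows, set
\[ \xi_i:=\frac hN\Bigl(\lambda_i+N-i-\frac{|\lambda|}N\Bigr),\qquad \mu_\lambda:=\frac1N\sum_{i=1}^N\delta_{\xi_i}. \]
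The mean of $\mu_\lambda$ is $h(N-1)/2N\ge0$. Hence $\xi_1\ge0$ and $|\xi_i|\le N\xi_1$. Let $z_\lambda>\lambda_1-1$ solve $\sum_i(z_\lambda-\lambda_i+i)^{-1}=h$, and define
\[ E_\lambda:=z_\lambda-N\rho,\qquad k_\lambda:=N-\Bigl(\sigma^2\sum_i(z_\lambda-\lambda_i+i)^{-2}\Bigr)^{-1}. \]

\begin{theorem}\label{thm:shape}
Let $I$ be regular, with $\alpha_I<1$ on $(0,v_+)$. Let $\lambda$ be the shape of $T_I$ and put $Y:=K_I'+h_\infty+r$. Then for every $v\in(0,v_+)$:
\begin{enumerate}
\item[(i)] $\mu_\lambda$ converges in probability to a measure $\mu$, and $G_\mu(Y(v))=v$;
\item[(ii)] $\PP(\xi_1<Y(v))\to1$;
\item[(iii)] $\kappa_I''(hv)/(N\sigma(hv)^2)\to\alpha_I(v)$.
\end{enumerate}
Moreover, $E_\lambda=\kappa_I'(h)+o(\chi)$ and $k_\lambda=\kappa_I''(h)/\sigma^2+o(\Lambda)$ in probability.
\end{theorem}

\subsection{Gaussian Concentration}

The next inequality needs no assumption on the factors. Its proof applies the semigroup method for matrix-valued functions, as developed by Huang and Tropp \cite{HT}, to functions of the highest weight.

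\begin{proposition}\label{prop:conc}
Let $\lambda$ be the shape of $T_I$. Suppose $|f(\lambda)-f(\lambda')|\le D$ whenever $\lambda-\lambda'$ is a root. Then
\[ \log\E\,e^{f-\E f}\le(N+1)\,\kappa_I''(0)\,D^2. \]
\end{proposition}

\begin{proof}
Assume $\E f=0$. The space $V=\bigotimes_{m\in I}V^{(m)}$ is an irreducible representation of $SU(N)^I$. Let $\tau$ be the normalized trace on $V$. Let $F$ act as $f(\lambda)$ on the $\lambda$-isotypic component for the diagonal $U(N)$, so that $\E e^{\theta f}=\tau(e^{\theta F})$.

Let $X$ run over the operators by which an orthonormal basis of traceless Hermitian matrices acts on the individual factors. An operator $X$ acting on factor $m$ has $\tau(X^2)=\frac N{N-1}\kappa''_{\{m\}}(0)$. Therefore $\sum_XX^2$ is the scalar $\mathsf C:=N(N+1)\kappa_I''(0)$. Define
\[ \Gamma(A):=\sum_X[X,A]^*[X,A],\qquad P_s:=\exp\Bigl(-s\sum_X\operatorname{ad}_X^2\Bigr). \]

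The operator $\Gamma(F)$ commutes with the diagonal action, so it preserves the isotypic components. If $e$ lies in the $\lambda$-component, then $Xe$ has components only at $\lambda$ and at $\lambda$ plus a root, because these are the only possible constituents of $\mathfrak{sl}_N\otimes V_\lambda$. Hence $\|[X,F]e\|=\|(f(\lambda)-F)Xe\|\le D\|Xe\|$, and $\|\Gamma(F)\|\le\mathsf CD^2$.

Under $A\mapsto(g\mapsto gAg^{-1})$, the semigroup $P_s$ becomes the heat semigroup of $SU(N)^I$, whose Ricci curvature is $N/2$. The Bakry--\'Emery gradient bound \cite{BGL}, applied to the vector-valued functions $g\mapsto gFg^{-1}e$, gives $\|\Gamma(P_sF)\|\le e^{-Ns}\|\Gamma(F)\|$. By irreducibility, $P_sF\to\tau(F)=0$. Thus for $\theta>0$,
\[ \tau(Fe^{\theta F})=\int_0^\infty\sum_X\tau\bigl([X,P_sF]^*[X,e^{\theta F}]\bigr)\,ds. \]
In an eigenbasis of $F$ with eigenvalues $f_p$, we have $|[X,e^{\theta F}]_{pq}|\le\frac\theta2(e^{\theta f_p}+e^{\theta f_q})|[X,F]_{pq}|$. The commutators are skew-Hermitian, so by Cauchy--Schwarz the integrand is at most
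\[ \theta\,\tau\bigl(\Gamma(P_sF)e^{\theta F}\bigr)^{1/2}\tau\bigl(\Gamma(F)e^{\theta F}\bigr)^{1/2}\le\theta e^{-Ns/2}\,\mathsf CD^2\,\tau(e^{\theta F}). \]
Therefore $\frac d{d\theta}\log\tau(e^{\theta F})\le2\theta\mathsf CD^2/N$. Integrate over $0\le\theta\le1$.
\end{proof}

Adding a root to $\lambda$ moves $\mu_\lambda$ by at most $2h/N^2$ in the Wasserstein distance $W_1$. So for a regular block, and any functional $\Phi$ that is $1$-Lipschitz in $W_1$,
\begin{equation}\label{eq:conc}
\E\,e^{\theta N(\Phi(\mu_\lambda)-\E\Phi(\mu_\lambda))}\le e^{C\theta^2},\qquad \PP\bigl(|\Phi(\mu_\lambda)-\E\Phi(\mu_\lambda)|>s\bigr)\le2e^{-cN^2s^2}.
\end{equation}

\subsection{One-Variable Characters}

The ratio $s_\lambda(e^u,1^{N-1})/s_\lambda(1^N)$ equals $(N-1)!\,(e^u-1)^{1-N}$ times the divided difference of $z\mapsto e^{uz}$ at the points $\lambda_i+N-i$, see \cite{GP}. Writing the divided difference as an integral over a simplex, we obtain
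\begin{equation}\label{eq:Z}
Z_\lambda(v):=\frac{N^Ne^{-hv|\lambda|/N}}{(N-1)!}\Bigl(\frac{e^{hv}-1}h\Bigr)^{N-1}\frac{s_\lambda(e^{hv},1^{N-1})}{s_\lambda(1^N)}=N^N\!\!\int_{s_i\ge0,\ \sum s_i=v}\!\!e^{N\sum s_i\xi_i}\,ds_1\cdots ds_{N-1}.
\end{equation}
Consequently, for every $\zeta>\xi_1$,
\begin{equation}\label{eq:Zq}
Z_\lambda(v)=e^{N(v\zeta-U_\lambda(\zeta))}q_\zeta(v),\qquad U_\lambda(\zeta):=\int\log(\zeta-\xi)\,d\mu_\lambda(\xi),
\end{equation}
where $q_\zeta$ is the density of a sum of independent exponential variables with rates $N(\zeta-\xi_i)$.

Let $Y_\lambda:=G_{\mu_\lambda}^{-1}$. For $\zeta=Y_\lambda(v)$, the density $q_\zeta$ is log-concave, with mean $v$ and variance in $[v^2/N,v^2]$. The value of a log-concave density at its mean is comparable to the inverse standard deviation. Hence, for fixed $v>0$ and large $N$, uniformly in $\lambda$,
\begin{equation}\label{eq:Psi}
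|\log Z_\lambda(v)-N\Psi_\lambda(v)|\le\log N,\qquad \Psi_\lambda(v):=\inf_{\zeta>\xi_1}\bigl(v\zeta-U_\lambda(\zeta)\bigr).
\end{equation}
This is a uniform form of the rank one asymptotics of Guionnet and Ma\"ida \cite{GM05}. The same authors used tilting by such integrals to study outliers of matrix sums \cite{GM20}.

\subsection{Proof of Theorem \ref{thm:shape}}

Let $\bar Z:=\E Z_\lambda$. Normalized characters multiply under tensor products, and $|\lambda|/N=\kappa_I'(0)$. Therefore
\begin{equation}\label{eq:Zbar}
\log\bar Z(v)=\kappa_I(hv)-hv\kappa_I'(0)+(N-1)\log\frac{e^{hv}-1}h+\log\frac{N^N}{(N-1)!}.
\end{equation}
So $\frac1N\log\bar Z$ converges on $(0,v_+)$ to a real analytic $F$ with $F'=Y$, and $Y'=(1-\alpha_I)r'<0$.

\textbf{Step 1.} We isolate the effect of the largest particle. Comparing variances in \eqref{eq:Z} at $v=0$ gives
\[ \E\operatorname{Var}(\mu_\lambda)=\frac{h^2(N+1)}{N^2}\Bigl(\kappa_I''(0)+\frac{N-1}{12}\Bigr)=O(1). \]
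Pass to a subsequence along which $\E\mu_\lambda$ converges to some $\mu$. By \eqref{eq:conc} and the second moment bound, $\E W_1(\mu_\lambda,\mu)\to0$. Another use of \eqref{eq:conc} gives events $\Omega_N$, with $\PP(\Omega_N^c)\le2e^{-cN^{3/2}}$, on which $W_1(\mu_\lambda,\mu)=o(1)$ uniformly.

By Jensen's inequality, $U_\lambda(\zeta)\le\log\zeta$. Thus $v'\xi_1-C\le\Psi_\lambda(v)\le v\xi_1+v$ for fixed $v'<v$, and \eqref{eq:Psi} yields
\begin{equation}\label{eq:crude}
\E\,e^{Nv\xi_1}\le e^{C_vN},\qquad v<v_+.
\end{equation}
In particular, $\xi_+:=\sup\operatorname{supp}\mu$ is finite. Define $U_\mu$ as in \eqref{eq:Zq}, and set
\[ \Psi(v):=\inf_{\zeta>\xi_+}\bigl(v\zeta-U_\mu(\zeta)\bigr),\qquad D(v,a):=\int_{\xi_+}^{\max(a,\xi_+)}\bigl(v-G_\mu(\zeta)\bigr)_+\,d\zeta. \]
By convexity, $\Psi(v)+D(v,a)$ is the infimum of $v\zeta-U_\mu(\zeta)$ over $\zeta>\max(a,\xi_+)$.

On $\Omega_N$ we have $\xi_1\ge\xi_+-o(1)$. For $\zeta\ge\max(\xi_1,\xi_+)+\eta$, the functions $U_\lambda$ and $U_\mu$ differ by at most $W_1(\mu_\lambda,\mu)/\eta$. Both are increasing, so restricting to such $\zeta$ changes either infimum by at most $v\eta+o(1)$. Hence $\Psi_\lambda(v)=\Psi(v)+D(v,\xi_1)+o(1)$ uniformly on $\Omega_N$. The event $\Omega_N^c$ is negligible by \eqref{eq:crude} and H\"older's inequality, and we conclude that
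\begin{equation}\label{eq:outlier}
\E\,e^{ND(v,\xi_1)}=e^{N(F(v)-\Psi(v))+o(N)},\qquad v<v_+.
\end{equation}

\textbf{Step 2.} We exclude outliers. Jensen's inequality gives $G_\mu(\zeta)\ge1/\zeta$, so $0\le D(v,a)\le va\,\mathbf 1_{a>1/v}$. By \eqref{eq:crude}, the left side of \eqref{eq:outlier} lies in $[1,2]$ when $v$ is small. Thus $F=\Psi$ and $G_\mu(Y(v))=v$ for small $v$.

The function $Y^{-1}$ is real analytic on $(Y(v_+-),\infty)$ and agrees with $G_\mu$ near $+\infty$. By Stieltjes inversion, $G_\mu$ has no real analytic continuation across $\xi_+$. Therefore $\xi_+\le Y(v_+-)$. It follows that $G_\mu(Y(v))=v$ and $F=\Psi$ on all of $(0,v_+)$. This determines $\mu$ and proves (i).

Fix $v<v'<v''<v_+$ and let $\cG:=\Omega_N\cap\{\xi_1\le Y(v')\}$. For $a>Y(v')$,
\[ D(v'',a)-D(v,a)\ge\int_{Y(v'')}^{Y(v')}\bigl(v''-G_\mu(\zeta)\bigr)\,d\zeta>0. \]
So \eqref{eq:outlier} at $v''$ gives $\E[e^{ND(v,\xi_1)};\xi_1>Y(v')]\le e^{-cN}$. Hence $\cG^c$ is exponentially unlikely, both under $\PP$ and under the tilted law $\PP_v:=(Z_\lambda(v)/\bar Z(v))\,\PP$. This proves (ii).

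\textbf{Step 3.} We show that $Y_\lambda(v)$ and $Y_\lambda'(v)$ concentrate under both laws. On $\cG$ they converge uniformly to $Y(v)$ and $Y'(v)$. Take a compact interval $J\subset(Y(v'),\infty)$ with $Y(v)$ in its interior. In the definition of $U_\lambda$, replace $\log$ by a smooth function with bounded derivatives that equals $\log$ on $[\min J-Y(v'),\infty)$. Call the result $\tilde U_\lambda$; on $\cG$ it agrees with $U_\lambda$ on $J$.

The variable $f=N\inf_{\zeta\in J}(v\zeta-\tilde U_\lambda(\zeta))$ equals $N\Psi_\lambda(v)$ on $\cG$, and $\E e^{\pm2(f-\E f)}\le C$ by \eqref{eq:conc}. By \eqref{eq:Psi}, the density of $\PP_v$ restricted to $\cG$ therefore has $L^2(\PP)$ norm at most $CN^2$.

By \eqref{eq:conc} and a net in $J$, the functions $\tilde U_\lambda'$ and $\tilde U_\lambda''$ are within $N^{-9/10}$ of their means on $J$, outside an event of probability $e^{-cN^{1/5}}$. On $\cG$ we have $\tilde U_\lambda'(Y_\lambda(v))=v$ and $Y_\lambda'(v)=1/\tilde U''_\lambda(Y_\lambda(v))$, and $\tilde U''_\lambda$ is bounded away from $0$ on $J$. So there are deterministic $y_N,y_N'$ such that
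\begin{equation}\label{eq:Yconc}
Y_\lambda(v)=y_N+O(N^{-9/10}),\qquad Y_\lambda'(v)=y_N'+O(N^{-9/10}),
\end{equation}
outside an event of probability $e^{-cN^{1/5}}$ under both $\PP$ and $\PP_v$.

\textbf{Step 4.} We identify $y_N$ and $y_N'$. On $\cG$, freeze $\zeta=Y_\lambda(v)$ in \eqref{eq:Zq}. The numbers $(\zeta-\xi_i)^{-1}$ are bounded and have average $v$, so a positive fraction of them exceed $v/2$. By Fourier inversion, the standardized version of $q_\zeta$ and its first two derivatives are within $O(N^{-1/2})$ of the standard Gaussian density and its derivatives. The variance of $q_\zeta$ is $-1/(NY_\lambda'(v))$. Hence
\[ (\log Z_\lambda)'(v)=NY_\lambda(v)+O(1),\qquad(\log Z_\lambda)''(v)=NY_\lambda'(v)+O(N^{1/2}). \]
For arbitrary $\lambda$, these derivatives are bounded by a polynomial in $N$ and $\xi_1$, by \eqref{eq:Z}. The moments of $\xi_1$ under $\PP_v$ are bounded, by \eqref{eq:crude}. Now use \eqref{eq:Yconc} in the identities
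\[ (\log\bar Z)'=\E_v(\log Z_\lambda)',\qquad(\log\bar Z)''=\E_v(\log Z_\lambda)''+\operatorname{Var}_v(\log Z_\lambda)'. \]
We find $(\log\bar Z)'(v)=Ny_N+O(N^{1/10})$ and $(\log\bar Z)''(v)=Ny_N'+O(N^{1/2})$. Since $y_N'\to Y'(v)$, formula \eqref{eq:Zbar} gives (iii).

Finally, $z_\lambda=|\lambda|/N-N+NY_\lambda(1)/h$ and $N-k_\lambda=-NY_\lambda'(1)/(h\sigma)^2$. Taking $v=1$ and using \eqref{eq:Zbar} again, with probability tending to one,
\[ E_\lambda=\kappa_I'(h)+O(N^{1/10}/h),\qquad k_\lambda=\kappa_I''(h)/\sigma^2+O(N^{1/2}). \]
This completes the proof.\qed

\section{A Single Tableau}\label{sec:tableau}

In this section $\lambda=\lambda(N)$ is deterministic. We assume that $\mu_\lambda\to\mu$ weakly and that $G_\mu(\zeta_*)=1$ for some $\zeta_*>\limsup\xi_1$. With $Y=G_\mu^{-1}$, put
\[ \alpha:=1-\frac{Y'(1)}{r'(1)},\qquad t:=\tfrac12\bigl(Y''(1)-(1-\alpha)r''(1)\bigr). \]
Then $k_\lambda/N\to\alpha<1$, and we assume $\alpha>0$. In the setting of Theorem \ref{thm:shape}, these numbers are $\alpha_I(1)$ and $t_I$.

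Let $T$ be a uniform tableau of shape $\lambda$, and let $L(i,j)$ be the passage values of its word. Let $\lambda^{(k)}$ be the shape filled by the letters $\le k$; these shapes form a uniform Gelfand--Tsetlin pattern. For $k=\lfloor k_\lambda+y\Lambda\rfloor$ and $x\ge0$, define
\[ A_i(y):=\frac{\lambda_i^{(k)}-E_\lambda-\rho k}\chi,\qquad S_N(x,y):=\frac{L(1+\lfloor x\Lambda\rfloor,k)-E_\lambda-\rho\cdot(k-\lfloor x\Lambda\rfloor)}\chi. \]

\begin{theorem}\label{thm:tableau}
We have $t>0$, and the following hold.
\begin{enumerate}
\item[(i)] $(A_i)_{i\ge1}$ converges in distribution to $\cA^t$, uniformly on compact sets.
\item[(ii)] $\lim_{M\to\infty}\limsup_N\PP\bigl(\sup_{|y|\ge M}A_1(y)\ge-M\bigr)=0$, where the supremum includes all levels $1\le k\le N$ with $|y|\ge M$.
\item[(iii)] $S_N$ converges in distribution to $\cS^t$, uniformly on compact subsets of $[0,\infty)\times\R$.
\end{enumerate}
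\end{theorem}

For shapes of order $N$, the extended Airy kernel was obtained in \cite{Pet,DM}, and the line ensemble for polygons in \cite{AH}. We also need $h\to0$, with no control of the left end of the shape, so we give a complete argument.

\subsection{Finite Dimensional Distributions}

We first prove that $t>0$ and that (i) holds for finite dimensional distributions.

\textbf{Step 1.} We recall the correlation kernel. For integers $m$ and $k$, let
\[ R_{m,k}(w):=\frac{\prod_{i=1}^N(w-\lambda_i+i)}{(w-m)(w-m+1)\cdots(w-m+N-k)}, \]
and call $\{m-N+k,\dots,m\}$ its \emph{string}. After cancellation, the poles of $R_{m,k}$ lie in the string and its zeros lie outside it. By \cite[Theorem 5.1]{Pet}, the points $(\lambda_i^{(k)}-i,k)$ form a determinantal process with kernel
\begin{multline}\label{eq:kernel}
\mathsf K(m_1,k_1;m_2,k_2)=-\mathbf 1_{k_2<k_1}\mathbf 1_{m_2\le m_1}\binom{m_1-m_2+k_1-k_2-1}{k_1-k_2-1}\\
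+\frac{(N-k_1)!}{(N-k_2-1)!}\frac1{(2\pi\bi)^2}\oint\oint\frac{R_1(w)}{R_2(z)}\frac{dz\,dw}{w-z}.
\end{multline}
Here $R_1=R_{m_1,k_1}$ and $R_2=R_{m_2-1,k_2+2}$. The $z$-contour encloses exactly those zeros of $R_2$ that lie to the right of its string. The $w$-contour encloses the $z$-contour and all poles of $R_1$.

For $m_1=m_2=m$ and $k_1=k_2=k$, a direct computation gives
\[ (N-k)(w-z)\frac{R_1(w)}{R_2(z)}=\frac{R_{m-1,k+1}(w)}{R_{m-1,k+1}(z)}-\frac{R_{m,k+1}(w)}{R_{m,k+1}(z)}. \]
Summing over $m$, the expected number of points of level $k$ in $[m,\infty)$ is
\begin{equation}\label{eq:count}
\frac1{(2\pi\bi)^2}\oint\oint\frac{R(w)}{R(z)}\frac{dz\,dw}{(w-z)^2}=\frac1{(2\pi\bi)^2}\oint\oint\frac{R'(w)}{R(z)}\frac{dz\,dw}{w-z},\qquad R=R_{m-1,k+1}.
\end{equation}

\textbf{Step 2.} We study the critical point. Take $k=k_\lambda+y\Lambda$ and $m=E_\lambda+\rho k+s\chi$, with $y,s$ bounded. Use the macroscopic coordinate $\zeta=\frac hN(w+N-|\lambda|/N)$. The string, with mass $1/N$ per point, converges to the uniform measure $\varpi$ of mass $1-\alpha$ on $[a_-,a_+]$, where
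\[ a_+=\zeta_*-(1-\alpha)r(1),\qquad a_-=a_+-(1-\alpha)h_\infty. \]
If $h_\infty=0$, then $\varpi$ is an atom. In either case $G_\varpi^{-1}(v)=a_++(1-\alpha)r(v)$. The function $H_N:=\frac1N\log(R_{m,k}(w)/R_{m,k}(z_\lambda))$ converges, near $\zeta_*$ and off the real line, to
\[ H(\zeta)=\int\log\frac{\zeta-\xi}{\zeta_*-\xi}\,d(\mu-\varpi)(\xi). \]
Comparing $G_\varpi^{-1}$ with $Y$ at $v=1$ gives $H'(\zeta_*)=H''(\zeta_*)=0$ and $H'''(\zeta_*)=2t/|Y'(1)|^3$.

Let $\Theta(\xi):=(\mu-\varpi)((\xi,\infty))$, so that $H'(\zeta)=\int\Theta(\xi)(\zeta-\xi)^{-2}d\xi$. If $h_\infty>0$, then $\mu$ has density at most $1/h_\infty$. So $\Theta$ decreases from $\alpha$ on $(-\infty,a_-)$, increases on $(a_-,a_+)$, and decreases to $0$ on $[a_+,\infty)$, all in the weak sense. The signed measure $\Theta(\xi)(\zeta_*-\xi)^{-2}d\xi$ annihilates affine functions of $(\zeta_*-\xi)^{-1}$. Hence $\Theta$ changes sign exactly twice, with pattern $+,-,+$, and
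\begin{equation}\label{eq:signs}
\Theta(a_--)<0<\Theta(a_+).
\end{equation}
Integrate against the monic quadratic in $(\zeta_*-\xi)^{-1}$ that vanishes at the two sign changes. This shows that $H'''(\zeta_*)>0$, that is, $t>0$.

Write $\ell=N-k$ and $\ell_0=N-k_\lambda$, so that $z_\lambda-m=\ell\rho-s\chi$. Replacing the sum over the string by an integral,
\[ (\log R_{m,k})'(z_\lambda)=-\frac{s\chi}{\ell\sigma^2}+O\Bigl(\frac hN\Bigr),\qquad(\log R_{m,k})''(z_\lambda)=\frac{1+O(N^{-2/3})}{\ell\sigma^2}-\frac1{\ell_0\sigma^2}. \]
Set $w=z_\lambda+\omega W$ with $\omega=\ell_0\sigma^2/\chi$. Since $h\omega/N\sim|Y'(1)|N^{-1/3}$, we obtain, for $|W|\le cN^{1/3}$,
\begin{equation}\label{eq:taylor}
NH_N=\frac{t+o(1)}3W^3+(y+o(1))W^2-(s+o(1))W+O(N^{-1/3}|W|^4).
\end{equation}

\textbf{Step 3.} We choose the contours. They are symmetric under conjugation, and we describe their upper halves. Lengths and distances in this step are macroscopic.

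The $w$-contour leaves $z_\lambda+\omega$ along a segment at angle $5\pi/12$. The $z$-contour leaves $z_\lambda-\omega$ along a segment at angle $7\pi/12$. Both segments have a small fixed length $\e$. At their far ends, $\Re H_N\le-c\e^3$ and $\Re H_N\ge c\e^3$ respectively, and $-C\e^3\le\Im H_N\le-c\e^3$ at both. From there, the $w$-contour follows the steepest descent line of $|R_1|$, and the $z$-contour follows the steepest ascent line of $|R_2|$. We call these the \emph{far parts}. After an arbitrarily small change of the segments, they avoid all critical points.

The value of $\Im H_N$ is constant along each far part. As $|\zeta|\to\infty$ we have $\Im H_N\ge-o(1)$, uniformly for large $N$, because $\alpha>0$. So the far parts stay in a fixed bounded set. They end at a zero of $R_1$ and at a pole of $R_2$ respectively, and they meet the real line only there.

We claim that the $w$-contour stays at a fixed distance $\eta$ from $a_\pm$. Choose $\eta$ small, so that the points $a_\pm\pm\eta$ are not atoms of $\mu$. Then $\Im H_N\to\Im H$ uniformly on the semicircles of radius $\eta$ about $a_\pm$.
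\begin{itemize}
\item If $h_\infty>0$, then $\Im H$ is continuous up to the real line, with boundary values $\pi\Theta$. By \eqref{eq:signs}, it is bounded away from $0$ on the semicircles.
\item If $h_\infty=0$, put $b=\Theta(a_+)-\Theta(a_--)>0$. As $\eta\to0$, we have $\Im H(a_++\eta e^{\bi\phi})\to\pi\Theta(a_+)-b\phi$ uniformly in $\phi$. By \eqref{eq:signs}, this is near $0$ only when $\phi$ is bounded away from $0$ and $\pi$. For such $\phi$, $\Re H=(b+o(1))\log(1/\eta)$ is large and positive.
\end{itemize}
In both cases, the $w$-contour cannot cross the semicircles once $\e$ is small enough. This proves the claim.

Outside the discs of radius $\eta/2$ about $a_\pm$, the functions $\Re H_N$ attached to $R_1$ and $R_2$ differ by $o(1)$. Hence the two contours are disjoint. The $w$-contour encloses $z_\lambda-\omega$, so it encloses the whole $z$-contour, which ends in the string of $R_2$. The left end of the $w$-contour is outside the string of $R_1$ and is not near $a_\pm$, so it lies to the left of both strings. The contours are therefore admissible in \eqref{eq:kernel}.

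It remains to bound the contribution of the far parts. They lie on real algebraic curves of degree $O(N)$. By Crofton's formula, their length in any disc of radius $\varrho$ is $O(N\varrho)$. Write $e^{NH_N}=P/Q$ for $R_1$, with $P,Q$ coprime and $Q$ monic. The zeros of $P$ and $Q$ are $O(N)$ in size and at least $h/N\ge e^{-CN}$ apart. So $|P|/(|P|+|Q|)$ has Lipschitz constant at most $e^{CN^2}$ on bounded sets. The gap between the values of $\Re H_N$ then keeps each far part at distance at least $e^{-CN^2}$ from the other contour. Summing over dyadic scales,
\[ \sup_w\int\frac{|dz|}{|w-z|}\le N^C. \]
On the far parts, $|e^{NH_N(w)}|$ and $|e^{-NH_N(z)}|$ are at most $e^{-cN}$. On the segments they are bounded, by \eqref{eq:taylor}. Thus the far parts contribute an exponentially small amount to the normalized integral in \eqref{eq:kernel}. The same holds for the second integral in \eqref{eq:count}, because $\int|R'(w)||dw|$ along a descent line equals the initial value of $|R|$.

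\textbf{Step 4.} We pass to the limit. Let $g(m,k):=(N-k)!\,R_{m,k}(z_\lambda)$ and multiply \eqref{eq:kernel} by $g(m_2,k_2)/g(m_1,k_1)$, which does not change the correlation functions. When $R_1$ and $R_2$ are normalized by their values at $z_\lambda$, the prefactor of the double integral becomes
\[ \frac{N-k_2}{(z_\lambda-m_2)(z_\lambda-m_2+N-k_2)}\sim\frac1{\omega\chi}. \]
By Stirling's formula, $g(m_2,k_2)/g(m_1,k_1)\sim(1-e^{-h})^{k_1-k_2}e^{-h(m_1-m_2)}$. So the binomial term becomes the transition probability of a walk with geometric steps of mean $\rho$ and variance $\sigma^2$. By the local limit theorem, \eqref{eq:taylor} and dominated convergence, $\chi$ times the conjugated kernel converges locally uniformly in $s_1,s_2$ to
\[ -\mathbf 1_{y_2<y_1}\frac{e^{-(s_1-s_2)^2/4(y_1-y_2)}}{\sqrt{4\pi(y_1-y_2)}}+\frac1{(2\pi\bi)^2}\iint\frac{e^{tW^3/3+y_1W^2-s_1W}}{e^{tZ^3/3+y_2Z^2-s_2Z}}\frac{dZ\,dW}{W-Z}. \]
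Writing $(W-Z)^{-1}=\int_0^\infty e^{-\theta(W-Z)}d\theta$ identifies this with the extended Airy kernel of $\cA^t$, up to conjugation. Likewise, \eqref{eq:count} converges to the expected number of points of $\cA^t(y)$ above $s$, which tends to $0$ as $s\to\infty$. So no points escape to $+\infty$, and the finite dimensional distributions of $(A_i)$ converge.

\subsection{Resampling and Proof of Theorem \ref{thm:tableau}(i) and (ii)}

We use Gibbs resampling in the manner of \cite{CH,DNV}. Condition on all entries of the pattern except $\lambda_i^{(j)}$ for $k<j<k'$. These entries form a uniform nondecreasing path between a floor given by line $i+1$ and a ceiling given by line $i-1$. The heat bath dynamics is monotone. So the path becomes stochastically smaller if we remove the floor and lower the endpoints.

Without floor or ceiling, the path is a geometric random walk bridge, which we call \emph{free}. On bounded rescaled intervals with bounded rescaled endpoints, it converges to a Brownian bridge of rate $2$. A free path with mean step $\rho'$ has linear expectation, and its variance $j$ steps from an endpoint is at most $j\rho'(1+\rho')$.

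\textbf{Proof of (i).} We prove asymptotic equicontinuity of $A_i$ on a compact interval by induction on $i$. Take $\e$ small, and then a grid $(y_l)$ of mesh $\delta$ small relative to $\e$. The limiting lines are continuous and strictly ordered. So finite dimensional convergence and the induction hypothesis show that, with probability close to one, for every $l$,
\[ |A_i(y_{l+1})-A_i(y_l)|<\e/10,\qquad A_{i-1}\ge A_i(y_l)+3\e\ \text{ on }[y_{l-1},y_{l+2}]. \]
For $i=1$ the second condition is omitted.

Resample a single cell and compare with a free path. The probability that $A_i$ drops below $A_i(y_l)-\e$ in that cell is at most $Ce^{-c\e^2/\delta}+o(1)$. The sum over all cells is small.

For upward excursions, consider the first level at which $A_i\ge A_i(y_l)+\e$, where $y_l$ is the preceding grid point. Resample line $i$ between this level and $y_{l+2}$. This does not affect the choice of level, the ceiling condition, or the event $A_i(y_{l+2})\ge A_i(y_l)-\e/5$. When the last two hold, comparison with a free path gives $A_i(y_{l+1})\ge A_i(y_l)+\e/5$ with conditional probability at least $1/2$, since $y_{l+1}$ lies in the first half of the resampled interval. It is unlikely that any grid increment is this large, so upward excursions are unlikely as well.

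\textbf{Proof of (ii).} Suppose $A_1(0)\ge-M$, and consider the last level with $y\ge M$ and $A_1(y)\ge-M$, if there is one. Resample the top line between $y=0$ and this level. There is no ceiling, so the line dominates a free path with both endpoints at rescaled height $-M+o(1)$. At $y=M$, that path has mean $-M+o(1)$ and variance at most $3M$. So for large $M$, we have $A_1(M)\ge-2M$ with conditional probability at least $1/2$. Hence
\[ \limsup_N\PP\Bigl(\sup_{y\ge M}A_1(y)\ge-M\Bigr)\le\PP\bigl(\cA_1^t(0)\le-M\bigr)+2\,\PP\bigl(\cA_1^t(M)\ge-2M\bigr). \]
The right side tends to $0$, because $\cA_1^t(M)+M^2/t$ has a fixed law. The range $y\le-M$ is treated in the same way.\qed

\subsection{The Airy Sheet and Proof of Theorem \ref{thm:tableau}(iii)}

In models with independent weights, translation invariance is built in. Here it comes from evacuation.

\begin{lemma}\label{lem:symmetry}
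The law of $(L(i,j))_{a\le i\le j\le b}$ is unchanged by reflecting the interval $[a,b]$ and by translating it inside $[1,N]$.
\end{lemma}

\begin{proof}
Given $\lambda^{(k)}$, the restriction of $T$ to the letters $\le k$ is uniform. Reversing a word and replacing each letter $i$ by $k+1-i$ induces a shape preserving involution of tableaux, the evacuation \cite[Appendix A.1]{Ful}. It exchanges $L(i,j)$ and $L(k+1-j,k+1-i)$. This gives the reflection of $[1,k]$ for every $k$. Composing the reflections of $[1,b]$ and $[1,b-a+1]$ translates $[a,b]$ to $[1,b-a+1]$, and the lemma follows.
\end{proof}

That line ensemble convergence and such symmetries imply sheet convergence is a principle of Dauvergne and Vir\'ag \cite{DV}. We give a short direct proof. After rescaling, we may assume $t=1$.

Give the site $(j,i)$ the weight $\lambda_i^{(j)}-\lambda_i^{(j-1)}$, which is the number of letters $j$ in row $i$. Then $L(j,j')$ is the lattice last passage value from $(j,N)$ to $(j',1)$. Exchanging the tails of two crossing paths gives
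\[ S_N(x,y)+S_N(x',y')\ge S_N(x,y')+S_N(x',y),\qquad x\le x',\ y\le y'. \]
So horizontal and vertical increments of $S_N$ in a rectangle lie between the corresponding increments on its sides. By Lemma \ref{lem:symmetry}, $S_N(x,\cdot)$ and $S_N(\cdot,y)$ have the laws of $A_1(\cdot-x)$ and $A_1(y-\cdot)$, up to rounding. Thus $S_N$ is tight with continuous limits. Let $(\cA,S)$ be a joint subsequential limit of $(A,S_N)$, and adjoin an Airy sheet $\cS$ coupled to $\cA$ as in (S2). We show that $S=\cS$.

Fix a starting letter $j_0$ and a site $p$ to its right. Let $\Delta(j)$ be the passage value from $p$ to $(j,1)$, minus $L(j_0,j)$. We claim that
\begin{equation}\label{eq:quasi}
\Delta(j_2)\ge\min\bigl(\Delta(j_1),\Delta(j_3)\bigr)\qquad\text{for }j_1<j_2<j_3\text{ to the right of }p.
\end{equation}
Indeed, an optimal path from $(j_0,N)$ to $(j_2,1)$ weakly separates $(j_1,1)$ from $(j_3,1)$. So it meets an optimal path from $p$ to one of these two sites, and exchanging tails gives \eqref{eq:quasi}.

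Let $0<x<x'$ be rational. Put $p$ on line $k$ at rescaled position $-\sqrt{k/2x'}$. Let $N\to\infty$ and then $k\to\infty$. By part (i), (S2) and continuity, the function $\cS(x',\cdot)-S(x,\cdot)$ satisfies \eqref{eq:quasi} on $\R$. By the one-point laws, its value at $y$ is $2(x'-x)y$ plus a tight error. It is therefore almost surely unbounded above as $y\to+\infty$, and \eqref{eq:quasi} forces it to be nondecreasing.

Letting $x'\downarrow x$, we see that $\cS(x,\cdot)-S(x,\cdot)$ is nondecreasing. Both terms have the law of $\cA_1(\cdot-x)$, so the increments of the difference have mean zero. The difference is therefore a random constant. Add $(y-x)^2$ to both terms and average over $y\in[0,M]$. By ergodicity, the two averages have the same deterministic limit, so the constant is zero. By continuity, $S=\cS$.\qed

\section{Composition of Blocks}\label{sec:composition}

Let $I$ be a regular block with $\alpha_I(1)>0$ and $\alpha_I<1$ on $(0,1]$. After decreasing $v_+$, Theorem \ref{thm:shape} applies. By (LR), we may then apply Theorem \ref{thm:tableau} conditionally on the shape of $T_I$. Hence $t_I>0$, and
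\begin{itemize}
\item[$(\ast)$] Theorem \ref{thm:tableau} and Lemma \ref{lem:symmetry} hold for $T_I$, with $t=t_I$ and with $E_\lambda$, $k_\lambda$ replaced by $\kappa_I'(h)$, $\kappa_I''(h)/\sigma^2$.
\end{itemize}
The new centerings are deterministic and additive in $I$.

\subsection{Proof of Theorem \ref{thm:landscape}}

By Theorem \ref{thm:shape}(iii), each $j_a/N$ has a limit in $(0,1)$. By $(\ast)$, translation invariance and (S1), each $\cL_N^{a,b}$ converges to $\cS^{t_b-t_a}$ on compact subsets of $\R^2$. Let $(\cL^{a,b})$ be a joint subsequential limit. The sheets $\cL^{a-1,a}$ are independent, since they come from disjoint blocks. Concatenating increasing subwords gives
\[ \cL^{a,b}(x_a,x_b)\ge\sup_{x_{a+1},\dots,x_{b-1}}\ \sum_{l=a+1}^b\cL^{l-1,l}(x_{l-1},x_l). \]
By (S3), the right side also has the law of $\cS^{t_b-t_a}$. The two sides therefore agree almost surely at rational points, and everywhere by continuity. This is the joint law of the sheets $\cL(\cdot,t_a;\cdot,t_b)$.\qed

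\subsection{Proof of Theorem \ref{thm:airy}}

Both blocks satisfy $(\ast)$. Since $t_{I_1},t_{I_2}>0$, the function $\alpha_{I_1}+\alpha_{I_2}$ has positive derivative at $1$. The existence of $u$ follows from Theorem \ref{thm:shape}(iii) and the intermediate value theorem. Convex functions that converge pointwise converge locally uniformly, so the blocks are regular at the scale $u$, with the same limits. We may thus assume $u=h$.

We will identify the limit by comparison with a model that uses only part of the alphabet. So consider, more generally, any two blocks satisfying $(\ast)$ with $N':=\lfloor\kappa''(h)/\sigma^2\rfloor\le N$. Delete all letters greater than $N'$, and let $\lambda$ be the shape of the remaining word. The theorem concerns the case $N'=N$.

\textbf{Step 1.} We express $\lambda_1+\dots+\lambda_p$ through $2p$ lines. Let $T^*$ be the evacuation of $T_{I_2}$ in the alphabet $[1,N']$. The rescaled lines $A$ of $T_{I_1}$ and $A^*$ of $T^*$ converge to independent ensembles $\cA$ and $\cA^*$, distributed as $\cA^{t_{I_1}}$ and $\cA^{t_{I_2}}$.

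Our word is Knuth equivalent to the word of $T_{I_1}$ followed by the reversed and complemented word of $T^*$. By row insertion, $\lambda_1,\dots,\lambda_p$ are unchanged if we keep only the first $p$ rows of $T_{I_1}$. Reversing and complementing the whole word shows the same for $T^*$. What remains is an array with $2p$ lines. By Greene's theorem, $\lambda_1+\dots+\lambda_p$ is the largest total length of $p$ disjoint weakly increasing subwords in it.

\textbf{Step 2.} We truncate. Assign to the letter $j$ the coordinate $y=(j-\kappa_{I_1}''(h)/\sigma^2)/\Lambda$. Delete the letters with $y>M$ from the first $p$ lines, and those with $y<-M$ from the last $p$ lines.

Inside the window $|y|\le M$, the Greene maximum is attained by $p$ disjoint lattice paths that start on the first $p$ lines and end on the last $p$ lines. Continued along their lines, these paths collect every remaining letter outside the window. So the truncated maximum is the number of those letters plus the maximum in the window. Subtract $p(\kappa'(h)+\rho N')$ and divide by $\chi$. By Theorem \ref{thm:tableau}(i), the result converges, jointly in $p$ and $M$, to
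\[ \Phi_{p,M}:=\sum_{i=1}^p\bigl(\cA_i(-M)+\cA_i^*(-M)\bigr)+\Pi_{p,M}. \]
Here $\Pi_{p,M}$ is the last passage value of $p$ disjoint paths on $[-M,M]$ across the functions
\[ \cA_p(y),\ \dots,\ \cA_1(y),\ -\cA_1^*(-y),\ \dots,\ -\cA_p^*(-y). \]

\textbf{Step 3.} We remove the truncation. An increasing subword that passes from the first block to the second at coordinate $y$ has rescaled length at most $A_1(y)+A_1^*(-y)$, up to rounding of the argument. It survives the truncation if $|y|\le M$. By Theorem \ref{thm:tableau}(i) and (ii), the supremum of this bound over all $y$ is tight, while its supremum over $|y|>M$ tends to $-\infty$ in probability as $N\to\infty$ and then $M\to\infty$. The truncated maximum for $M=1$ is a tight lower bound for the full one. So for large $M$ the truncated and full maxima coincide with probability close to one. The rescaled sums $\lambda_1+\dots+\lambda_p$ therefore converge jointly to $\Phi_p:=\lim_M\Phi_{p,M}$.

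\textbf{Step 4.} We identify the limit. The law of $(\Phi_p)$ depends only on $(t_{I_1},t_{I_2})$. Multiplying both times by $\e$ multiplies $(\Phi_p)$ by $\e^{1/3}$.

Take $h=1$, and let the blocks consist of $\lfloor\gamma_1N^2\rfloor$ and $\lfloor\gamma_2N^2\rfloor$ copies of the defining representation. Then $K_{I_a}(v)=\gamma_a(e^v-1-v)$ and $\alpha_{I_a}(v)=\gamma_a(e^v-1)^2$, so $t_{I_a}$ is proportional to $\gamma_a$. Any ratio of times can be realized with $(\gamma_1+\gamma_2)(e-1)^2<1$. In that case the union of the blocks satisfies $(\ast)$, and $\lambda$ is level $N'$ of its tableau. By Theorem \ref{thm:tableau}(i) at $y=0$, the sequence $(\Phi_p-\Phi_{p-1})_p$ is $(t_{I_1}+t_{I_2})^{1/3}$ times the Airy point process. By scaling, this holds for all pairs of times.\qed

\begin{remark}
The identity found in Step 4 is known. For $p=1$ it is the variational identity for two Airy processes that goes back to \cite{Joh03}; for general $p$ see \cite{DZ}.
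\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary \ref{cor:tensor}}

\textbf{Proof of (a).} Take $h$ constant. We have $\kappa''_{\{m\}}(0)=O(N)$. By \eqref{eq:Z} and \eqref{eq:Psi}, $\frac1N\kappa_{\{m\}}(u)$ converges on $(0,g_{\mu_m})$ to an analytic function with derivative $G_{\mu_m}^{-1}(u)-1-\rho(u)$. So the single factor $m$ is a regular block whenever $h<g_{\mu_m}$, and
\[ \alpha_{\{m\}}(u/h)=1+\frac{(G_{\mu_m}^{-1})'(u)}{\sigma(u)^2}\in[0,1). \]
The derivative of the function in (a) is $\bigl(\sum_m\alpha_{\{m\}}(u/h)-1\bigr)\sigma(u)^2$, and it is negative near $0$. Let $h$ be the smallest critical point. The numbers $\alpha_{\{m\}}(1)$ are less than $1$ and sum to $1$, so at least two of them are positive. Let $I_1$ consist of one such factor and $I_2$ of all the others; the order of the factors does not affect \eqref{eq:law}. Theorem \ref{thm:airy} applies.

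\textbf{Proof of (b).} Under these assumptions, $\frac1N\kappa_{\{1\}}$ converges uniformly in a complex neighborhood of $0$ \cite[Theorem 4.2]{BG15}. The second derivative of the limit at $0$ is $\beta=\operatorname{Var}(\mu_1)-1/12$, where $\mu_1$ is the limit measure as in (a). This measure has density at most $1$ and is not uniform on a unit interval, so $\beta>0$. Take $h=(n\beta)^{-1/2}$. By Taylor expansion, a block of $(\theta+o(1))n$ factors is regular, with
\[ K_I(v)=\theta v^2/2,\qquad\alpha_I(v)=\theta v^2,\qquad t_I=\theta. \]
Apply Theorem \ref{thm:airy} to the two halves.

\textbf{Proof of (c).} For a fixed partition $\nu$, the number of letters $1$ in a uniform tableau has mean $|\nu|/N$, and it exceeds $1$ with probability $O(N^{-2})$. So $\kappa_{\{1\}}(u)=|\nu|(e^u-1)/N+O(N^{-2})$. For constant $h$, each half of the product is regular, with $\alpha_I(v)=\frac12\gamma|\nu|(e^{hv}-1)^2$. Choose $h$ so that $\gamma|\nu|(e^h-1)^2=1$.\qed

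\subsection{Proof of Corollary \ref{cor:matrix}}

For $a\in\R^N$, let $M_a$ denote a unitarily invariant matrix with spectrum $a$. Put $\delta=(N-1,\dots,0)$. The Harish-Chandra and Weyl formulas give
\[ \E\,e^{\tr(\operatorname{diag}(z)M_{\lambda+\delta})}=\frac{s_\lambda(e^{z_1},\dots,e^{z_N})}{s_\lambda(1^N)}\ \E\,e^{\tr(\operatorname{diag}(z)M_\delta)}. \]
Hence, for $\lambda$ distributed by \eqref{eq:law} and independent summands,
\[ M_{\lambda+\delta}+M_\delta^{(1)}+\dots+M_\delta^{(n-1)}\overset d=M_{\nu^1+\delta}+\dots+M_{\nu^n+\delta}. \]

Take $h=e^{-N}$, and let $\nu^m$ be the spectrum of $NX_m/h$, rounded down. By Weyl's inequality, the spectrum of $\sum_mX_m$ can be coupled with $h\lambda/N$ so that they differ by $O(nh)$. The first formula, with $z=(hv,0,\dots,0)$, also gives
\[ \kappa_{\{m\}}(hv)=\log\E\,e^{Nv(X_m)_{11}}+O(hN),\qquad h\kappa'_{\{m\}}(0)=O(h),\qquad h^2\kappa_{\{m\}}''(0)\le2\tr X_m^2+O(h^2N^2). \]
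Since $\log n=o(N)$, the errors remain exponentially small after summing over $m$. So Theorem \ref{thm:airy} applies to the $\nu^m$ and proves the first statement.

For the second, center the matrices, and scale them so that the smallest critical point is $1$. The estimate \eqref{eq:Psi} concerns the simplex integral in \eqref{eq:Z} and holds for arbitrary real $\xi_i$. It gives $K_{\{m\}}'(v)=G_{\mu_m}^{-1}(v)-1/v$, and so $\alpha_{\{m\}}(v)=1+v^2(G_{\mu_m}^{-1})'(v)\in[0,1)$. The argument now finishes as in the proof of Corollary \ref{cor:tensor}(a).\qed

\end{document}
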